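\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{tikz}
\usepackage[shortlabels]{enumitem}
\usepackage[square]{natbib}
\usepackage{hyperref}

\renewcommand{\emptyset}{\varnothing}
\DeclareMathOperator{\skel}{Skel}
\DeclareMathOperator{\lk}{link}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\df}{def}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Balls and spheres that cannot be partitioned}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A pure simplicial complex is partitionable if its faces can be split into intervals whose tops are facets. We construct a $3$-ball with $28$ vertices that is not partitionable, and non-partitionable PL spheres in every dimension $d \geq 27$. This gives negative answers to the partitionability problems for balls and for spheres. The balls can also be made flag. To pass from balls to spheres, we ask which co-skeleton can hold the tops of the intervals, and prove a counting identity over links which shows that the obstruction accumulates under joins. It follows that the Stanley depth of a sphere can be arbitrarily far below its depth.
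\end{abstract}

\section{Introduction} \label{sec:introduction}

A natural way to understand a simplicial complex is to distribute its faces among its facets. A pure complex is \emph{partitionable} if this can be done so that each facet receives an interval of the face poset. The $h$-vector of such a complex counts these intervals by size, which explains why it is non-negative. Every shellable complex is partitionable; see \citet[Section~III.2]{Stanley96} for background, and \citet{CGS} for a recent analogue for the $\mathbf{cd}$-index.

Cohen--Macaulay complexes also have non-negative $h$-vectors, and \citet{Stanley79} and, for posets, \citet{Garsia} conjectured that they are partitionable. \citet{DGKM} disproved Stanley's conjecture by glueing together copies of a subcomplex of the non-shellable ball of \citet{Ziegler}, and \citet{JKV} later found balanced counterexamples. These complexes are not manifolds, since they contain triangles that lie in three or more tetrahedra. Duval et al.\ therefore asked whether every simplicial \emph{ball} is partitionable. The corresponding question for \emph{spheres} is older: see \citet{KO}, who obtain a positive answer for several classes of spheres. To our knowledge, both questions have remained open. We show that the answer to each is no.

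We borrow some terminology from \citet{Rowlands}, who studies a complex through its \emph{co-skeletons}, the sets of faces above a given dimension. He shows that the homology of links, summed over the faces of one dimension, measures the change from one co-skeleton to the next, and he uses this to characterise Cohen--Macaulay complexes \citep[Theorems~4.1 and~5.3]{Rowlands}. We use a counting identity that also involves a sum over links. We allow intervals with arbitrary tops, record how many co-skeletons each top misses, and compute the average of this number from the partitions induced on links. An obstruction that is only visible among the facets of a small ball then becomes an obstruction deep inside a large one, where it survives when the ball is closed up into a sphere.

Section~\ref{sec:preliminaries} contains definitions. Section~\ref{sec:general} records how partitions restrict to links and induced subcomplexes, and Section~\ref{sec:key} proves the counting identity (Theorem~\ref{thm:key}). In Section~\ref{sec:balls} we isolate a configuration of tetrahedra, called a \emph{wing}, from the argument of Duval et al. We fit many wings into one $3$-ball, and deduce that non-partitionable $d$-balls exist exactly when $d \geq 3$, even among flag complexes (Theorems~\ref{thm:ball} and~\ref{thm:flag}). In Section~\ref{sec:spheres} we construct non-partitionable spheres (Theorem~\ref{thm:sphere}), and show that no bounded relaxation of partitionability holds for all spheres (Theorem~\ref{thm:gap}).

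\section{Preliminaries} \label{sec:preliminaries}

Most of the material in this section is standard. The exceptions are the notions of $k$-partition and defect.

\subsection{Simplicial complexes}

All complexes are finite abstract simplicial complexes, and contain the empty face. We write faces by juxtaposition, so $uvw$ means $\{u,v,w\}$. A complex is \emph{pure} if its \emph{facets} (maximal faces) all have the same dimension, and \emph{flag} if every set of pairwise adjacent vertices is a face. The \emph{link} of a face $\rho$ in $\Delta$ is
\[
\lk_\Delta \rho \coloneqq \{ \sigma : \sigma \cap \rho = \emptyset,\ \sigma \cup \rho \in \Delta \},
\]
and the \emph{closed star} of a vertex is the subcomplex generated by the faces containing it. The \emph{join} $\Delta_1 * \Delta_2$ of complexes on disjoint vertex sets consists of all unions $\sigma_1 \cup \sigma_2$ with $\sigma_j \in \Delta_j$. Following \citet{Rowlands}, the \emph{$k$th co-skeleton} of $\Delta$ is
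\[
\skel^c_k \Delta \coloneqq \{ \sigma \in \Delta : \dim \sigma > k \}.
\]

An \emph{interval partition} $\cP$ of $\Delta$ is a decomposition of $\Delta$ into pairwise disjoint non-empty intervals
\[
[R,T] \coloneqq \{ \sigma : R \subseteq \sigma \subseteq T \}, \qquad T \in \Delta.
\]
If $\sigma$ lies in the interval $[R,T]$ of $\cP$, we call $T$ the \emph{top} of $\sigma$ and write $T = \tp_\cP \sigma$. We say that $\cP$ is a \emph{$k$-partition} if all of its tops lie in $\skel^c_k \Delta$.

Suppose $\Delta$ is pure of dimension $d$. It is \emph{partitionable} if it has a $(d-1)$-partition, that is, an interval partition whose tops are facets. The \emph{defect} of a face $\sigma$ is
\[
\df_\cP \sigma \coloneqq d - \dim \tp_\cP \sigma.
\]
This is the number of co-skeletons $\skel^c_k \Delta$, for $-1 \leq k < d$, that do not contain the top of $\sigma$. Thus $\cP$ is a $(d-c)$-partition if and only if every defect is less than $c$. For a non-empty set $\Omega$ of faces, $\df_\cP(\Omega)$ denotes the average defect of the faces in $\Omega$.

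\subsection{Topology}

By a \emph{ball} or a \emph{sphere} we mean a simplicial complex that is a PL ball or a PL sphere, and a \emph{disc} is a $2$-ball. In a $d$-ball $B$, each $(d-1)$-face lies in one or two facets. Those that lie in only one generate the \emph{boundary} $\partial B$, and faces outside $\partial B$ are \emph{interior}. An edge of a $3$-ball is interior exactly when its link is a cycle.

We will need the following basic facts from PL topology.

\begin{thm}[{\citep[Chapters~2 and~3]{RS}}] \label{thm:PL}
\leavevmode
\begin{enumerate}[(a)]
\item A join $B_1 * \dotsb * B_n$ of balls is a ball, with boundary $\bigcup_j B_1 * \dotsb * \partial B_j * \dotsb * B_n$. In particular, a cone over a ball is a ball. The suspension of a sphere is a sphere.
\item If $B$ and $B'$ are $d$-balls and $B \cap B'$ is a $(d-1)$-ball contained in both $\partial B$ and $\partial B'$, then $B \cup B'$ is a $d$-ball.
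\item If $B$ is a $d$-ball and $x$ is a new vertex, then $\widehat B \coloneqq B \cup (x * \partial B)$ is a $d$-sphere.
\end{enumerate}
\end{thm}

In part (b), the facets of $\partial(B \cup B')$ are the facets of $\partial B$ and of $\partial B'$ that do not lie in $B \cap B'$.

\section{First results about partitions} \label{sec:general}

We start with two properties of intervals that will be used without further comment. If two faces have the same top $T$, then their intersection has top $T$. And if $\sigma$ has top $T$ and $\sigma \subseteq \tau \subseteq T$, then $\tau$ has top $T$.

Next we restrict a partition to part of a link. Given a set $U$ of vertices and a face $\rho \in \Delta$ disjoint from $U$, let
\[
\Delta[\rho, U] \coloneqq \{ \sigma \subseteq U : \sigma \cup \rho \in \Delta \}.
\]
This is the subcomplex of $\lk_\Delta \rho$ induced on $U$.

\begin{lma} \label{lem:restrict}
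Every interval partition $\cP$ of $\Delta$ induces an interval partition $\cP[\rho,U]$ of $\Delta[\rho,U]$, in which
\[
\tp_{\cP[\rho,U]} \sigma = U \cap \tp_\cP(\sigma \cup \rho).
\]
\end{lma}

\begin{proof}
For $\sigma \subseteq U$, the set $\sigma \cup \rho$ lies in $[R,T]$ if and only if
\[
R \setminus U \subseteq \rho \subseteq T \qquad \text{and} \qquad R \cap U \subseteq \sigma \subseteq T \cap U.
\]
The first condition does not involve $\sigma$. Take the intervals $[R \cap U, T \cap U]$, as $[R,T]$ ranges over the intervals of $\cP$ that satisfy it.
\end{proof}

Choosing $U$ to be the complement of $\rho$ gives a familiar fact.

\begin{crl} \label{crl:link}
Every link in a partitionable complex is partitionable. In particular, cones and suspensions of non-partitionable complexes are non-partitionable.
\end{crl}

At the other extreme, we may take $\rho = \emptyset$. This tells us how much a ball can gain from being closed up into a sphere.

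\begin{crl} \label{crl:cap}
Let $B$ be a ball, and let $\cP$ be an interval partition of the sphere $\widehat B$. Then $B$ has an interval partition $\cQ$ with
\[
\df_\cQ \sigma \leq \df_\cP \sigma + 1 \qquad \text{for all $\sigma \in B$.}
\]
If the tops of $\cP$ are facets, then every top of $\cQ$ is a facet of $B$ or a facet of $\partial B$.
\end{crl}

\begin{proof}
Let $U$ be the vertex set of $B$, and put $\cQ \coloneqq \cP[\emptyset,U]$. By Lemma~\ref{lem:restrict}, the top of each face is unchanged, except that it loses the cone vertex $x$ if it contained $x$.
\end{proof}

So a non-partitionable ball need not give a non-partitionable sphere. We need a ball that cannot be partitioned even when the tops are allowed one co-skeleton further down.

\section{The key counting identity} \label{sec:key}

Let $\Delta_1, \dotsc, \Delta_n$ be pure complexes on disjoint vertex sets $U_1, \dotsc, U_n$, and let $\Delta$ be their join. Choose a non-empty set of faces $\Omega_j \subseteq \Delta_j$ for each $j$, and define
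\[
\Omega \coloneqq \{ \omega_1 \cup \dotsb \cup \omega_n : \omega_j \in \Omega_j \text{ for all $j$} \}, \qquad
\Omega^j \coloneqq \{ \omega \setminus U_j : \omega \in \Omega \}.
\]
For $\rho \in \Omega^j$ we have $\Delta[\rho,U_j] = \Delta_j$. A single partition of the join therefore induces many partitions of each factor, one for each link. They may all be different, but together they determine the average defect.

\begin{thm} \label{thm:key}
For every interval partition $\cP$ of $\Delta$,
\[
\df_\cP(\Omega) = \sum_{j=1}^n \frac{1}{\# \Omega^j} \sum_{\rho \in \Omega^j} \df_{\cP[\rho,U_j]}(\Omega_j).
\]
\end{thm}

\begin{proof}
Codimension is additive over the factors of a join: for every face $T \in \Delta$,
\[
\dim \Delta - \dim T = \sum_{j=1}^n \big( \dim \Delta_j - \dim (T \cap U_j) \big).
\]
Take $T = \tp_\cP \omega$, where $\omega \in \Omega$. By Lemma~\ref{lem:restrict}, $T \cap U_j$ is the top of $\omega \cap U_j$ in the partition $\cP[\omega \setminus U_j, U_j]$. Hence
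\[
\df_\cP \omega = \sum_{j=1}^n \df_{\cP[\omega \setminus U_j,\, U_j]} (\omega \cap U_j).
\]
Now average over $\omega \in \Omega$. For each $j$, the map $\omega \mapsto (\omega \setminus U_j,\ \omega \cap U_j)$ is a bijection from $\Omega$ to $\Omega^j \times \Omega_j$, so the $j$th term averages to the $j$th term of the claimed formula.
\end{proof}

\section{Balls} \label{sec:balls}

To apply Theorem~\ref{thm:key}, we need a ball together with a set of faces whose average defect is always positive. We will find one in dimension~$3$.

\subsection{Wings}

A \emph{wing} in a $3$-ball is a tuple $(v,u,p,w,z)$ of distinct vertices with the following properties:
\begin{enumerate}[(W1)]
\item the link of the edge $vu$ is a cycle, and $pw$ is an edge of this cycle;
\item for every other edge $e$ of this cycle, $v \cup e$ is a boundary triangle;
\item $puwz$ is a facet, and $uwz$ is a boundary triangle.
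\end{enumerate}
The \emph{facets} of the wing are $puwz$ and the facets containing $vu$. Its \emph{tip} is the vertex $v$, and its \emph{hinge} is the edge $uw$. Its \emph{outer faces} are the boundary triangles named in (W2) and (W3), and its \emph{inner faces} are $vu$ and $puw$. Outer and inner faces are together called \emph{special}.

Both inner faces are interior faces of the ball: the first by (W1), and the second because it lies in the two facets $vupw$ and $puwz$. Note also that every facet containing a special face is a facet of the wing.

\begin{lma} \label{lem:wing}
Suppose all special faces of a wing have defect $0$ in some interval partition. Then the top of its tip or the top of its hinge is a facet of the wing.
\end{lma}

\begin{proof}
The top of $vu$ is a facet $vu \cup e$, where $e$ is an edge of the cycle in (W1).

Suppose $e \neq pw$. The outer face $v \cup e$ lies in no other facet, so its top is $vu \cup e$ as well. Hence this facet is the top of $vu \cap (v \cup e) = v$.

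Now suppose $e = pw$. The top of $puw$ is either $vupw$ or $puwz$. In the first case, $vupw$ is the top of $vu \cap puw = u$, and therefore of $uw$. In the second case, we use the outer face $uwz$, whose top can only be $puwz$. This facet is then the top of $puw \cap uwz = uw$.
\end{proof}

\begin{rmk}
This deduction is essentially due to \citet{DGKM}. In their labelling of Ziegler's ball, their relative complex contains the two wings $(5,2,1,6,9)$ and $(5,4,1,8,9)$. They apply the pigeonhole principle to several copies of it, all glued along one disc, and the result is not a manifold once there are three copies. We will use only two copies of a complex, but with more wings in each.
\end{rmk}

\begin{prop} \label{prop:count}
Suppose a $3$-ball has $N$ wings, no two of which share a facet, and these wings have $s$ distinct tips and hinges in total. Then in every interval partition, at least $N - s$ of their special faces have positive defect.
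\end{prop}

\begin{proof}
By Lemma~\ref{lem:wing}, a wing whose special faces all have defect $0$ contains the top of one of the $s$ tips and hinges. Each face has only one top, and each facet belongs to at most one of the wings, so there are at most $s$ such wings. Each of the other wings has a special face of positive defect. These faces are distinct, because two wings with a common special face would have a common facet.
\end{proof}

\subsection{A ball with many wings}

Fix $m \geq 3$. Take distinct vertices $v$, $o$ and $a_i, p_i, u_i, w_i, z_i$, where the index $i$ is read modulo $m$. Let $D$ be the complex generated by the triangles
\[
o p_i w_i, \quad o w_i p_{i+1}, \quad u_i p_i w_i, \quad u_i a_i p_i, \quad u_i a_i w_i.
\]
This is a disc: it is a wheel with centre $o$ and rim $p_1 w_1 \dotsm p_m w_m$, with a subdivided triangle attached along each edge $p_i w_i$. Let $X$ be the complex generated by the cone $v * D$ and the tetrahedra
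\begin{equation} \label{eq:three}
p_i u_i w_i z_i, \quad o p_i w_i z_i, \quad o w_i z_i p_{i+1}.
\end{equation}
Finally, let $A$ be the complex generated by the triangles
\begin{equation} \label{eq:A}
o p_i z_i, \quad o z_i p_{i+1}, \quad p_i u_i z_i, \quad u_i a_i p_i, \quad u_i a_i w_i.
\end{equation}
See Figure~\ref{fig:sector}.

\begin{figure}
\centering
\begin{tikzpicture}[scale=0.9, line join=round]
\foreach \s/\shift in {L/0, R/7} {
  \coordinate (o\s) at (\shift,0);
  \coordinate (p\s) at (\shift-1.4,1.6);
  \coordinate (w\s) at (\shift+1.4,1.6);
  \coordinate (u\s) at (\shift,2.5);
  \coordinate (a\s) at (\shift,3.7);
  \coordinate (q\s) at (\shift+2.2,0);
}
\coordinate (z) at (7,1.4);
\draw (oL)--(pL)--(aL)--(wL)--(qL)--cycle;
\draw (oL)--(wL)--(pL)--(uL)--(wL) (uL)--(aL);
\fill [black!15] (oR)--(pR)--(aR)--(wR)--(uR)--(z)--(qR)--cycle;
\draw (oR)--(pR)--(aR)--(wR)--(qR)--cycle;
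\draw (pR)--(uR)--(aR) (pR)--(z)--(uR) (oR)--(z)--(qR) (z)--(wR);
\draw [very thick] (uR)--(wR);
\foreach \s in {L,R} {
  \fill (o\s) circle (1.5pt) node [below] {$o$};
  \fill (p\s) circle (1.5pt) node [left] {$p_i$};
  \fill (w\s) circle (1.5pt) node [right] {$w_i$};
  \fill (u\s) circle (1.5pt) node [above left, inner sep=1pt] {$u_i$};
  \fill (a\s) circle (1.5pt) node [above] {$a_i$};
  \fill (q\s) circle (1.5pt) node [below] {$p_{i+1}$};
}
\fill (z) circle (1.5pt) node [below left, inner sep=2pt] {$z_i$};
\end{tikzpicture}
\caption{One sector of $D$ (left), and the part of $\partial X$ that replaces it (right). The disc $A$ is shaded, and the hinge is drawn thick.} \label{fig:sector}
\end{figure}

\begin{lma} \label{lem:X}
The complex $X$ is a $3$-ball, and $A$ is a disc in its boundary. For each $i$, the tuple $(v,u_i,p_i,w_i,z_i)$ is a wing of $X$ with three outer faces, none of which lies in $A$.
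\end{lma}

\begin{proof}
The cone $v * D$ is a ball with boundary $D \cup (v * \partial D)$. For $i = 1, \dotsc, m$, add the three tetrahedra in \eqref{eq:three} in the order listed.
\begin{itemize}
\item The first has a new vertex $z_i$, so it meets the earlier complex in the triangle $u_i p_i w_i$.
\item The second has a new edge $o z_i$, so it meets the earlier complex in $o p_i w_i$ and $p_i w_i z_i$.
\item The third has a new edge $z_i p_{i+1}$, so it meets the earlier complex in $o w_i z_i$ and $o w_i p_{i+1}$.
\end{itemize}
Each of these intersections is a disc in the boundary of the earlier complex, so $X$ is a ball by Theorem~\ref{thm:PL}(b). Its boundary triangles are those in \eqref{eq:A}, together with
\[
v a_i p_i, \quad v a_i w_i, \quad u_i w_i z_i, \quad v w_i p_{i+1}, \quad w_i z_i p_{i+1}.
\]

The first two families in \eqref{eq:A} form a wheel with centre $o$. The remaining triangles can be attached in the order listed, each along one boundary edge and with one new vertex. Thus $A$ is a disc.

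The link of $v u_i$ is the cycle $a_i p_i w_i$, and $p_i u_i w_i z_i$ is a facet. We have just seen that $v a_i p_i$, $v a_i w_i$ and $u_i w_i z_i$ are boundary triangles outside $A$. This verifies (W1)--(W3).
\end{proof}

We would like to glue two copies of $X$ along $A$, so that they share their hinges. However, $A$ is not an induced subcomplex of $X$, so the result would not be a simplicial complex. The remedy is to insert a collar, which is pinched along the hinges.

\begin{prop} \label{prop:Y}
For each $m \geq 3$, there is a $3$-ball $Y_m$ with $8m+4$ vertices and $27m$ facets that has $2m$ wings with the following properties. No two of the wings share a facet, each has three outer faces, and in total they have two tips and $m$ hinges.
\end{prop}

\begin{proof}
Let $H \coloneqq \{u_1, w_1, \dotsc, u_m, w_m\}$. The only edges of $X$ between vertices of $H$ are the hinges $u_i w_i$, and these lie in $A$.

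We enlarge $X$ in steps, one for each vertex $y$ of $A$ that is not in $H$. Throughout, we keep track of a ball and of a copy of $A$ in its boundary, which we call the \emph{current disc}. Initially these are $X$ and $A$. In the step for $y$, take a new vertex $y'$, and attach the cone with apex $y'$ over the closed star of $y$ in the current disc. This star is a disc, so we still have a ball. Replacing $y$ by $y'$ in the current disc gives a disc in the boundary of the new ball, and this becomes the current disc. Let $Z$ and $A'$ be the ball and the disc at the end of this process. Boundary triangles of $X$ outside $A$ are never used in an attachment, so they are boundary triangles of $Z$ outside $A'$.

We claim that every face $\sigma$ of $Z$ whose vertices lie in $A'$ is a face of $A'$. If $\sigma \subseteq H$, then $\sigma$ is a face of $X$, so it is contained in a hinge, and hinges lie in $A'$. Otherwise, let $y'$ be the last vertex of $\sigma$ to be created. Then $\sigma$ belongs to the cone attached in the step for $y$. Since $y$ is not a vertex of $A'$, we have $y \notin \sigma$, so $\sigma$ lies in the current disc just after this step. None of its vertices is replaced later, which proves the claim.

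Now let $X'$ be the copy of $X$ in which each vertex $y \notin H$ is renamed $y'$, where $v'$ is one further new vertex. The copy of $A$ in $X'$ is $A'$. The vertices common to $Z$ and $X'$ are those of $A'$, so the claim gives $Z \cap X' = A'$. Therefore
\[
Y_m \coloneqq Z \cup X'
\]
is a ball, by Theorem~\ref{thm:PL}(b).

The facets of $Y_m$ containing $v$ all lie in $X$, and those containing $v'$ all lie in $X'$. The outer faces from Lemma~\ref{lem:X} and their copies in $X'$ remain in the boundary. Hence
\[
(v, u_i, p_i, w_i, z_i) \qquad \text{and} \qquad (v', u_i, p_i', w_i, z_i')
\]
are wings of $Y_m$. They have no facets in common, their tips are $v$ and $v'$, and their hinges are the $m$ edges $u_i w_i$.

Finally, $X$ has $5m+2$ vertices, of which $3m+2$ are duplicated. Each of $X$ and $X'$ has $8m$ facets. The collar has one facet for each incidence between a triangle in \eqref{eq:A} and a vertex outside $H$, and there are $11m$ such incidences.
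\end{proof}

Propositions~\ref{prop:count} and~\ref{prop:Y} combine to give the estimate that we need.

\begin{crl} \label{crl:defect}
In every interval partition of $Y_m$, at least $m-2$ of the $10m$ special faces have positive defect. If every top is a facet or a boundary triangle, then at least $m-2$ of the $6m$ outer faces have positive defect.
\end{crl}

\begin{proof}
Apply Proposition~\ref{prop:count} with $N = 2m$ and $s = m+2$. For the second statement, recall that inner faces are interior, so their tops cannot be boundary triangles.
\end{proof}

\begin{thm} \label{thm:ball}
The $3$-ball $Y_3$, which has $28$ vertices and $81$ facets, is not partitionable. Non-partitionable $d$-balls exist if and only if $d \geq 3$.
\end{thm}

\begin{proof}
By Corollary~\ref{crl:defect}, every interval partition of $Y_3$ has a face of positive defect. Repeated cones over $Y_3$ give examples in all higher dimensions, by Corollary~\ref{crl:link}. Balls of dimension at most $2$ are shellable, and hence partitionable.
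\end{proof}

\subsection{Flag balls}

The obstruction only involves the wings, so we are free to subdivide the rest of the ball. The first subdivision in the next proof is the kind used by \citet{JKV} to obtain balanced complexes.

\begin{thm} \label{thm:flag}
For every $d \geq 3$, there is a flag $d$-ball that is not partitionable.
\end{thm}

\begin{proof}
A cone over a flag complex is flag, so it suffices to treat $d = 3$. In $Y_3$, stellarly subdivide the edges $a_i w_i$ and $a_i' w_i$, with new vertices $b_i$ and $b_i'$ respectively, and call the result $Y$. The link of $v u_i$ becomes the $4$-cycle $p_i w_i b_i a_i$, and the boundary triangle $v a_i w_i$ is split into $v w_i b_i$ and $v b_i a_i$. So all six wings are still wings in $Y$, and they still share no facets.

Let $W$ be the subcomplex generated by the facets of the wings. We check that $W$ is flag. The maximal cliques in the graph of a single wing are exactly its five facets. A clique of $W$ that contains a vertex belonging to only one wing is a clique of that wing. The vertices belonging to several wings are $v$, $v'$ and those in $H$, and the maximal cliques among them are the faces $v u_i w_i$ and $v' u_i w_i$.

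Let $\widetilde Y$ be the derived subdivision of $Y$ relative to $W$. It has the vertices of $W$, and one vertex $\hat\tau$ for each face $\tau \in Y \setminus W$. Its faces are the sets
\[
\sigma \cup \{ \hat\tau_1, \dotsc, \hat\tau_r \}, \qquad \text{where $\sigma \in W$, $r \geq 0$ and $\sigma \subseteq \tau_1 \subsetneq \dotsb \subsetneq \tau_r$.}
\]
In a clique of $\widetilde Y$, the vertices of $W$ form a face $\sigma$, because $W$ is flag. The remaining vertices correspond to a chain of faces, each containing every vertex of $\sigma$. Thus $\widetilde Y$ is a flag ball.

The facets of the wings have not been subdivided, so (W1)--(W3) still hold in $\widetilde Y$. Proposition~\ref{prop:count}, with $N = 6$ and $s = 5$, shows that $\widetilde Y$ is not partitionable.
\end{proof}

\section{Spheres} \label{sec:spheres}

Write $Y_m^{*n}$ for the join of $n$ copies of $Y_m$, on disjoint vertex sets $U_1, \dotsc, U_n$. By Theorem~\ref{thm:PL}, this is a ball of dimension $4n-1$, and closing it up with a cone gives a sphere of the same dimension. According to Corollary~\ref{crl:cap}, the cone can absorb one unit of defect. According to Theorem~\ref{thm:key} and Corollary~\ref{crl:defect}, each factor contributes a fixed fraction of a unit. It remains to take enough factors.

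\begin{thm} \label{thm:sphere}
For every $d \geq 27$, there is a $d$-dimensional PL sphere that is not partitionable.
\end{thm}

\begin{proof}
By Corollary~\ref{crl:link}, we may take suspensions, so it is enough to consider $d = 27$. Let $B \coloneqq Y_{15}^{*7}$, and suppose that the $27$-sphere $\widehat B$ is partitionable. Corollary~\ref{crl:cap} gives an interval partition $\cQ$ of $B$ whose tops are facets of $B$ or of $\partial B$. In particular, all defects in $\cQ$ are at most $1$.

By the description of $\partial B$ in Theorem~\ref{thm:PL}(a), a top of $\cQ$ meets each $U_j$ in a facet or a boundary triangle of the $j$th factor. So by Lemma~\ref{lem:restrict}, each induced partition $\cQ[\rho,U_j]$ satisfies the hypothesis of the second part of Corollary~\ref{crl:defect}. Let $\Omega_j$ be the set of $90$ outer faces in the $j$th factor. Then
\[
\df_{\cQ[\rho,U_j]}(\Omega_j) \geq \frac{13}{90} \qquad \text{for all $j$ and all $\rho \in \Omega^j$.}
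\]
Theorem~\ref{thm:key} now gives
\[
\df_\cQ(\Omega) \geq 7 \cdot \frac{13}{90} = \frac{91}{90} > 1,
\]
which is a contradiction.
\end{proof}

With more factors, the same argument rules out any prescribed number of co-skeletons.

\begin{thm} \label{thm:gap}
For every $c \geq 1$, there is a PL sphere of dimension $d = 48c + 47$ that has no $(d-c)$-partition.
\end{thm}

\begin{proof}
Let $n \coloneqq 12(c+1)$ and $B \coloneqq Y_{12}^{*n}$, so that $\dim B = 4n - 1 = d$. Let $\cP$ be any interval partition of $\widehat B$, and let $\cQ$ be the partition of $B$ given by Corollary~\ref{crl:cap}. This time, take $\Omega_j$ to be the set of all $120$ special faces in the $j$th factor. By Corollary~\ref{crl:defect}, their average defect is at least $10/120$ in every interval partition of that factor. Hence Theorem~\ref{thm:key} gives
\[
\df_\cQ(\Omega) \geq \frac{n}{12} = c+1.
\]
Some face therefore has defect at least $c+1$ in $\cQ$, and its defect in $\cP$ is at least $c$.
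\end{proof}

This has an algebraic meaning. For a field $\Bbbk$, the \emph{Stanley depth} of the Stanley--Reisner ring $\Bbbk[\Delta]$ equals the largest $r$ for which $\Delta$ has an interval partition whose tops all have at least $r$ vertices \citep[Section~2]{HVZ}. The conjecture of \citet{Stanley82} that Stanley depth is at least depth was disproved by \citet{DGKM}. If $\Delta$ is a $d$-sphere, then $\Bbbk[\Delta]$ is Gorenstein of depth $d+1$ \citep[Chapter~II]{Stanley96}, so Theorem~\ref{thm:gap} has the following consequence.

\begin{crl} \label{crl:sdepth}
For every $c \geq 1$ and every field $\Bbbk$, there is a Gorenstein Stanley--Reisner ring over $\Bbbk$ whose Stanley depth is at most its depth minus $c$.
\end{crl}

\begin{rmk}
By \citet[Theorem~5.3 and Corollary~3.2]{Rowlands}, each co-skeleton of a ball or a sphere has reduced homology in at most one degree, exactly as for a shellable complex. Theorem~\ref{thm:gap} shows that this homological regularity does not guarantee a partition with tops in any co-skeleton of bounded codimension.
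\end{rmk}

\begin{rmk}
The dimension in Theorem~\ref{thm:ball} is optimal, but we have no reason to think that the dimension in Theorem~\ref{thm:sphere} is. Our argument does not decide whether all $d$-spheres are partitionable for $3 \leq d \leq 26$. It also does not produce flag spheres, or address Garsia's conjecture on order complexes.
\end{rmk}

\begin{thebibliography}{99}

\bibitem[Caster et~al.(2026)]{CGS}
F.~Caster, D.~Guyer, and J.~A. Samper.
\newblock Poset partitions and the combinatorics of the $\mathbf{cd}$-index.
\newblock Preprint, arXiv:2602.02913, 2026.

\bibitem[Duval et~al.(2016)]{DGKM}
A.~M. Duval, B.~Goeckner, C.~J. Klivans, and J.~L. Martin.
\newblock A non-partitionable Cohen--Macaulay simplicial complex.
\newblock \emph{Advances in Mathematics}, 299:381--395, 2016.

\bibitem[Garsia(1980)]{Garsia}
A.~M. Garsia.
\newblock Combinatorial methods in the theory of Cohen--Macaulay rings.
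\newblock \emph{Advances in Mathematics}, 38:229--266, 1980.

\bibitem[Herzog et~al.(2009)]{HVZ}
J.~Herzog, M.~Vladoiu, and X.~Zheng.
\newblock How to compute the Stanley depth of a monomial ideal.
\newblock \emph{Journal of Algebra}, 322:3151--3169, 2009.

\bibitem[Juhnke-Kubitzke and Venturello(2019)]{JKV}
M.~Juhnke-Kubitzke and L.~Venturello.
\newblock A balanced non-partitionable Cohen--Macaulay complex.
\newblock \emph{Algebraic Combinatorics}, 2:1149--1157, 2019.

\bibitem[Kleinschmidt and Onn(1996)]{KO}
P.~Kleinschmidt and S.~Onn.
\newblock Signable posets and partitionable simplicial complexes.
\newblock \emph{Discrete \& Computational Geometry}, 15:443--466, 1996.

\bibitem[Rourke and Sanderson(1972)]{RS}
C.~P. Rourke and B.~J. Sanderson.
\newblock \emph{Introduction to Piecewise-Linear Topology}.
\newblock Springer, 1972.

\bibitem[Rowlands(2022)]{Rowlands}
R.~Rowlands.
\newblock Topology of complements of skeletons.
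\newblock arXiv preprint, 2022.

\bibitem[Stanley(1979)]{Stanley79}
R.~P. Stanley.
\newblock Balanced Cohen--Macaulay complexes.
\newblock \emph{Transactions of the American Mathematical Society}, 249:139--157, 1979.

\bibitem[Stanley(1982)]{Stanley82}
R.~P. Stanley.
\newblock Linear Diophantine equations and local cohomology.
\newblock \emph{Inventiones Mathematicae}, 68:175--193, 1982.

\bibitem[Stanley(1996)]{Stanley96}
R.~P. Stanley.
\newblock \emph{Combinatorics and Commutative Algebra}.
\newblock Birkh\"auser, second edition, 1996.

\bibitem[Ziegler(1998)]{Ziegler}
G.~M. Ziegler.
\newblock Shelling polyhedral 3-balls and 4-polytopes.
\newblock \emph{Discrete \& Computational Geometry}, 19:159--174, 1998.

\end{thebibliography}

\end{document}
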